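\documentclass[aps,pra,notitlepage,twocolumn,nofootinbib]{revtex4-1}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\ket}[1]{\vert #1\rangle}
\newcommand{\bra}[1]{\langle #1\vert}
\newcommand{\proj}[1]{\ket{#1}\bra{#1}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\Hp}{H_{\rm pen}}
\newcommand{\id}{\openone}

\begin{document}

\title{Adiabatic quantum computation with an adversarially wrong Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An analog quantum computer is programmed through its couplings, and a problem on $n$ qubits ordinarily requires them to be accurate to $1/\poly(n)$. Repetition encoding reduces independent errors in a classical problem Hamiltonian by the square root of the qubit overhead, but it leaves the driver unprotected and does nothing against systematic errors. Here we prove that an accuracy of $1/\polylog(n)$ suffices, with no statistical assumption on the errors. We encode any linear interpolation between local Hamiltonians into a two-body Hamiltonian of bounded strength and degree, using polylogarithmically many qubits per term. The encoded system may suffer any local perturbation of inverse polylogarithmic strength per qubit, including correlated, noncommuting and adversarial ones. Its low-energy sector still reproduces the target with inverse polynomial error in operator norm, up to an overall scale and a change of schedule. The ground state remains decodable, and the gap shrinks only polynomially. The encoding combines a form of the target that is insensitive to its own coefficients with a clock that applies transversal gates to a quantum code one site at a time. The result concerns closed systems, and it stops short of a constant threshold.
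\end{abstract}

\maketitle

\section{Introduction}
\noindent
Adiabatic quantum computation (AQC) \cite{Farhi} and analog quantum simulation replace the discrete gates of the circuit model by a Hamiltonian whose couplings specify the problem. Hardware sets these couplings only approximately. The total error grows with the size of the system, while the energy differences to be resolved do not, so a large device of fixed precision tends to solve the wrong problem \cite{Albash,Pearson}. In the circuit model the corresponding difficulty was removed in two stages. Shor showed that an inverse polylogarithmic error per gate is tolerable \cite{Shor}, and the threshold theorem improved this to a constant \cite{AB}. We know of no counterpart of either statement for the ground state of a general programmed Hamiltonian.

Several partial remedies exist. Young, Blume-Kohout and Lidar \cite{YBL}, building on \cite{PAL}, showed that $K$-fold repetition reduces independent, zero-mean errors in a final Ising Hamiltonian by $\sqrt K$. They left open a two-body encoding of the whole computation, and a fault-tolerance theorem. The method has since been nested \cite{Vinci} and tested experimentally \cite{Pearson}. Energy penalties \cite{JFS,BFZ} suppress the errors that a code detects. They can be made two-body \cite{ML,Cao}, and Cao \emph{et al.}\ \cite{Cao} suppress one-qubit errors with penalties polynomial in the system size. Errors in the encoded couplings themselves remain undetectable, and codes of large distance appear to demand interactions of large weight \cite{YSB}. Stability theorems protect an idle code space \cite{BHM,YL,DR}, in which a circuit can be run by adiabatic deformation \cite{Cesare}. For suitable many-body phases one can estimate local quantities despite noise \cite{Trivedi}, or by extrapolation from polylogarithmic gadget strengths \cite{HC}. Mizel \cite{Mizel} embeds a fault-tolerant circuit in a ground state and notes a tolerance to implementation errors, but we know of no bound on its gap under extensive perturbations. To our knowledge, every guarantee for a general target under worst-case errors has required the errors to be polynomially smaller than the largest coupling.

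We reduce this requirement from polynomial to polylogarithmic, which gives the analog of Shor's result for control errors. Every term of the encoded Hamiltonian may be wrong, including the penalties and the driver. The ingredients have precedents: history states \cite{KSV} and their use for Hamiltonian simulation \cite{Kohler,ZA}, magic states \cite{BK}, the cyclic clock gadget of K\"onig \cite{Koenig}, the use of a decaying clock state to set energy scales by Bausch \cite{Bausch}, and local Schrieffer--Wolff theory \cite{BDL,ADHH}. Our contribution is an arrangement of them in which a local error can only rescale coefficients on which the answer does not depend, together with the proof that this survives errors on all qubits at once.

Section~\ref{sec:problem} sets out the error model and shows where repetition fails. Section~\ref{sec:protect} states the theorem, describes the encoding and applies it to optimization. Section~\ref{sec:two} reduces the interactions to two-body ones and assembles the proof. Section~\ref{sec:disc} discusses the limitations. The longer derivations are in the appendices.

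\section{Problem statement}
\label{sec:problem}

\subsection{Error model}
The target is an interpolation on $n$ qubits,
\begin{equation}
H(s)=(1-s)H_D+sH_P,\qquad 0\le s\le1 .
\end{equation}
The driver $H_D$ and the problem Hamiltonian $H_P$ are sums of nontrivial Pauli strings with coefficients in $[-1,1]$. Let $L\ge n$ bound the sum of the weights of these strings, so that $\norm{H(s)}\le L$. Quadratic unconstrained binary optimization (QUBO) has a transverse field for $H_D$ and an Ising model for $H_P$. Simulation of a single Hamiltonian is the case $H_D=H_P$.

An \emph{interaction} is an operator with a specified decomposition $V=\sum_SV_S$, where $V_S$ acts on the nonempty set $S$ of qubits. Its strength per qubit is
\begin{equation}
\norm V_\kappa=\max_i\sum_{S\ni i}e^{\kappa|S|}\norm{V_S}.
\end{equation}
Norms without a subscript are operator norms. The device adds to the programmed Hamiltonian an unknown interaction $\Delta H$ with Hermitian terms. We assume only that $\norm{\Delta H}_\kappa\le\epsilon$ for a suitable constant $\kappa$. This allows errors of order $\epsilon$ in all fields and couplers of a bounded-degree device, as well as stray interactions off the hardware graph. The errors may be chosen with full knowledge of the encoding.

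To say what it means for such a device to work, we use a variant of the notion of simulation in \cite{BH}. A Hamiltonian $H$ \emph{reduces} to $H_{\rm eff}$, with error $e$ and margin $g$, if there are a Hermitian $H'$, an isometry $\Phi$ and a real $E$ with
\begin{equation}
\norm{H-H'}\le e,\qquad H'\Phi=\Phi(H_{\rm eff}+E),
\end{equation}
such that all eigenvalues of $H'$ on the complement of the range of $\Phi$ exceed the ground energy of $H_{\rm eff}+E$ by at least $g$. Reductions compose by substituting the second into the block singled out by the first. The isometries multiply, the error is $e_1+e_2$, and the margin is $\min(g_1-e_2,g_2)$.

We call a family of operators \emph{sparse} if each acts on $O(1)$ qubits and each qubit is acted on by $O(1)$ of them.

\subsection{Example of a failure of repetition}
Consider the ladder of \cite{YBL}. It has two ferromagnetic chains of length $n$, joined by one antiferromagnetic rung of unit strength, with the other rungs set to zero. Suppose that each idle rung has a ferromagnetic offset $\epsilon$. Aligning the chains costs energy $2$ and gains $2(n-1)\epsilon$, so the intended states cease to be ground states once $\epsilon>1/(n-1)$. Repetition multiplies both the cost and the gain by $K$, and the same inversion occurs for every $K$.

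Even for independent errors, summing equivalent logical operators does not extend to the driver. If $\overline Z$ has $K$ representatives with disjoint supports, then $\overline X$ must overlap each of them, and has weight at least $K$.

\section{Protecting AQC with a clock encoding}
\label{sec:protect}

\subsection{General protection scheme}
Let $0<\delta\le1/2$ be the desired accuracy and put $N=L/\delta$. By increasing $L$ we may assume that $N$ exceeds any fixed constant.

\begin{theorem}
\label{thm}
There are constants $c$ and $\kappa$ such that, for every target, one can construct in time $\poly(N)$ a smooth path $\overline H(s)$ and a decoding unitary $\mathcal D$ with the following properties.

(a) $\overline H(s)$ acts on $O(L\log^cN)$ qubits. It is the sum of a sparse family of one- and two-qubit terms of norm at most one.

(b) There is $\epsilon=\Omega(\log^{-c}N)$ such that, for every $s$ and every $\Delta H$ with $\norm{\Delta H}_\kappa\le\epsilon$, the Hamiltonian $\overline H(s)+\Delta H$ reduces to $\gamma H(s')$ with error $\gamma\delta$ and margin $3L\gamma$. Here $\gamma=\Omega(N^{-c})$, $s'\in[0,1]$, and $s'=s$ when $s\in\{0,1\}$.

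(c) The isometry of this reduction satisfies $\norm{\mathcal D\Phi-\id\otimes\ket\xi}\le\delta$ for some state $\ket\xi$. The decoded qubits can be read in the computational basis by measuring all physical qubits in that basis and processing the outcome classically in time $\poly(N)$.
\end{theorem}

The quantities $\gamma$, $s'$, $\Phi$ and $\xi$ depend on $\Delta H$, but $\mathcal D$ does not. Some uncertainty in $\gamma$ is unavoidable, since a slight rescaling of $\overline H$ is itself an admissible error. Rounding is also admissible, so $O(\log\log N)$ bits per coupling suffice.

The first step of the encoding moves the numerical data of the problem out of the coefficients. A \emph{Clifford reflection} is a Hermitian Clifford unitary $R=\id-2\Pi$, where $\Pi$ is a projector.

\begin{proposition}
\label{p:logical}
There is a sparse family of $M=O(L\log N)$ Clifford reflections $R_a=\id-2\Pi_a$ on $O(L\log N)$ qubits, with weights $w_a(s)\in[N^{-26},1]$ affine in $s$, that has the following property. Whenever $w_a'/w_a(s)\in[\frac12,2]$ for all $a$, the Hamiltonian $\sum_aw_a'\Pi_a$ reduces to $\gamma_1H(s')$ with error $\gamma_1\delta/2$ and margin $3L\gamma_1$. Here $s'$ is as in Theorem~\ref{thm} and $\Omega(N^{-27})\le\gamma_1\le N^{-24}$. The isometry is within $\delta/2$ of $\mathcal D_1^\dagger(\id\otimes\ket{\xi_1})$, where $\mathcal D_1$ is a fixed circuit that permutes computational basis states up to phases.
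\end{proposition}

The proof is in Appendix~\ref{app:logical}. The couplings of the target are written as binary digits in a circuit. The history states of that circuit are the common kernel of a set of projectors, and a common kernel does not depend on the weights.

The second step realizes $\sum_aw_a\Pi_a$ in such a way that errors can change only the weights. Let $\ell$ be a large integer such that $M$ and the number of logical qubits are at most $2^\ell$, and $w_a\ge2^{-\ell}$. Put $m=20\ell$.

\emph{The code.} Each logical qubit is stored in a block of the triangular square-octagon color code of distance $2m+1$. We use the following facts \cite{BMD,LAR}. A block is a planar patch of width $O(m)$ with $b=\Theta(m^2)$ qubits. Its stabilizer generators are $X_f=\prod_{j\in f}X_j$ and $Z_f=\prod_{j\in f}Z_j$. Each face $f$ has four or eight qubits, and each qubit lies on at most three faces. The Hadamard, phase and CNOT gates are transversal, and they preserve the group generated by the $X_f$ and $Z_f$ of the participating blocks, separately for each $f$.

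Write $\mathcal E$ for the encoding of all blocks. For each $a$ there are then gates $u_{a,j}$, acting on the $j$th qubits of the blocks involved in $R_a$, that preserve these face groups and satisfy
\begin{equation}
\label{eq:transv}
u_{a,1}\cdots u_{a,b}\,\mathcal E=\mathcal E R_a .
\end{equation}

\emph{The clock.} Take a binary tree with $M$ leaves, all at depth $\ell_0=\lceil\log_2M\rceil$. Prolong leaf $a$ by a path of $4\ell$ vertices, which we call its stalk. To the end of the stalk attach two chains, $x_{a,1},\dots,x_{a,b}$ and $y_{a,1},\dots,y_{a,b}$. Every vertex except the root carries a clock qubit, which is \emph{occupied} when it equals $1$. The \emph{clock checks} are the projectors onto the following events:
\begin{enumerate}
\item a qubit is occupied but its parent qubit is empty;
\item two siblings in the binary tree are both occupied;
\item $x_{a,1}=y_{a,1}=1$ and $x_{a,b}=y_{a,b}=0$.
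\end{enumerate}
A clock string $z$ is \emph{legal} if none of these occurs. In a legal string the occupied qubits form a single path from the root, which may fork at the end of one stalk $a$. The occupied lengths $(|x_a|,|y_a|)$ then lie on the boundary of the square $[0,b]^2$. We call these $4b$ strings \emph{ring} $a$. Its bottom side has $|y_a|=0$ and its right side has $|x_a|=b$. The empty string is denoted by $o$.

The gates of Eq.~\eqref{eq:transv} are applied along the bottom side. For $z=(j,0)$ in ring $a$ with $0<j<b$, let $u_z=u_{a,1}\cdots u_{a,j}$. For all other legal strings let $u_z=\id$. Define
\begin{equation}
\iota_z=\ket z\otimes u_z\mathcal E .
\end{equation}

\emph{The code checks.} The stabilizers must follow the partly applied gate. Fix a site $j_f$ in each face. For a generator $\mathsf s\in\{X_f,Z_f\}$ of some block and a legal $z$, let $\mathsf s^z$ be its conjugate by all the $u_{a,j}$ that act on that block and have $j\in f$, $x_{a,j}=1$ and $y_{a,j_f}=0$. On the bottom side this is conjugation by the gates applied so far. On the right side it changes the generators of some face groups, and elsewhere it does nothing. Hence for each legal $z$ the operators $\mathsf s^z$ commute and stabilize exactly the range of $u_z\mathcal E$.

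Call two generators neighbors if any of their conjugates overlap. The \emph{window} of $\mathsf s$ is the set of $O(1)$ clock qubits on which its conjugates and those of its neighbors depend. The \emph{code check} for $\mathsf s$ acts as $(\id-\mathsf s^z)/2$ if the window agrees with some legal $z$, and as zero otherwise. These projectors commute even on illegal strings: if two neighbors are both active, one legal $z$ describes them both.

Let $\Hp$ be the sum of all clock checks and code checks. They form a sparse family of commuting projectors, and the kernel of $\Hp$ is the direct sum of the ranges of the $\iota_z$.

\emph{The hopping terms.} Join two legal strings by an edge $e$ if they differ in one qubit. Among legal strings, the endpoints of $e$ are singled out by a projector $C_e$ on $O(1)$ other clock qubits. It requires the parent of the flipped qubit to be occupied and its children to be empty. In the binary tree it also requires the sibling to be empty, and in a ring it selects the side by testing an end of the other chain. Define, on the flipped qubit and the data,
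\begin{equation}
h_e=C_e\,\big(r_e\ket0-\ket1u_e\big)\big(r_e\bra0-u_e^\dagger\bra1\big).
\end{equation}
Here $u_e=u_{a,j}$ on the $j$th bottom edge of ring $a$, and $u_e=\id$ otherwise. The bias is
\begin{equation}
r_e=\begin{cases}
1/2&\text{in the binary tree},\\
w_a^{1/(8\ell)}/2&\text{in stalk }a,\\
1&\text{in a ring}.
\end{cases}
\end{equation}
Outside the rings, $\frac14\le r_e\le\frac12$. The last bottom edge of each ring, from $(b-1,0)$ to $(b,0)$, is its \emph{link}. Without the links, the legal strings form a tree $\mathcal T$ rooted at $o$. With $\mu=b^{-8}$ and $\lambda=b^{-14}$, the encoded Hamiltonian is
\begin{equation}
\label{eq:clk}
H_{\rm clk}=\Hp+\lambda\sum_{e\in\mathcal T}h_e+\lambda\mu\sum_{{\rm links}\ e}h_e .
\end{equation}

A \emph{rotation of strength $v$} is a product of unitaries $e^{A_j}$, where the $A_j$ are interactions with anti-Hermitian terms and $\sum_j\norm{A_j}_2\le v$.

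\begin{proposition}
\label{p:clock}
There is a constant $\kappa_0\ge2$ such that, if $\norm{\Delta H}_{\kappa_0}\le\lambda^2$, then $H_{\rm clk}+\Delta H$ reduces to
\begin{equation}
\label{eq:main}
\gamma_2\sum_aw_a'\Pi_a,\qquad w_a'=w_a\,[1+O(1/b)],
\end{equation}
with error $O(2^{-3\ell}\gamma_2)$ and margin $\gamma_2$, where $\gamma_2\ge2^{-10\ell}/\poly(\ell)$. The isometry is within $O(2^{-3\ell})$ of $U(\ket{\xi_2}\otimes\mathcal E)$, for a clock state $\ket{\xi_2}$ and a rotation $U$ of strength $O(\lambda)$.
\end{proposition}

Appendix~\ref{app:clock} gives the derivation, and the mechanism is as follows. At every position of the clock the data lie in a code of large distance, so no local operator can see them. The logical state affects the energy only through interference between the two ways around a ring, which differ by $R_a$. Errors can change the amplitudes along a ring, but they cannot change the operator acquired by going around it. The tree allows only one ring to be occupied at a time, and the stalks suppress processes that visit two rings in succession.

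\subsection{Example of a protected optimization}
Let $H_P$ be a QUBO Hamiltonian whose optimal value is separated from all other values by at least $\Delta_0\le1$, and take $\delta\le\Delta_0/4$. Any ground state of $\overline H(1)+\Delta H$ has energy within $2\gamma\delta$ of the minimum of the Hamiltonian $H'$ supplied by Theorem~\ref{thm}(b). Its weight outside the image under $\Phi$ of the optimal configurations is therefore at most $2\delta/\Delta_0$. By part (c), measurement and classical decoding return an exact optimum with probability $1-O(\delta/\Delta_0)$.

For the ladder, or any bounded-degree instance with fields and couplings in $\{0,\pm1\}$, this takes $n\,\polylog(n)$ qubits. It tolerates errors of size $1/\polylog(n)$, whereas repetition failed at $1/n$.

The path is protected as well. Suppose that $H(s)$ has a unique ground state with gap at least $\Delta_0$ for all $s$. By Weyl's inequality, $\overline H(s)+\Delta H(s)$ then has gap at least $\gamma\Delta_0/2$ for all $s$. The first two derivatives of $\overline H(s)$ have norm $\poly(N)$, and we assume the same of $\Delta H(s)$. The adiabatic theorem \cite{JRS} bounds the error after time $t_f$, for a twice continuously differentiable path with gap $g$, by a constant times
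\[
\frac1{t_f}\max_s\left(\frac{\norm{\dot H}+\norm{\ddot H}}{g^2}+\frac{\norm{\dot H}^2}{g^3}\right).
\]
A device that starts in its ground state thus finds the optimum in time $\poly(N)$.

\section{Formulation in terms of two-body interactions}
\label{sec:two}
\noindent
The terms of Eq.~\eqref{eq:clk} have constant weight, which we lower with the gadget of Oliveira and Terhal \cite{OT}. A gadget of moderate strength makes an extensive error \cite{BDLT}. Here that error is harmless, because it is one more contribution to $\Delta H$.

Let $H$ be the sum of a sparse family of Pauli strings on $Q$ qubits, with coefficients in $[-1,1]$ and maximum weight $k\ge3$. Write each term of weight $k$ as $J\sigma_1\sigma_2\sigma_3$, where $\sigma_1$ and $\sigma_2$ are two of its one-qubit factors. Give it a mediator qubit $i$, with $n_i=\proj1_i$. Let $H_{\rm rest}$ contain the other terms, and set
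\begin{align}
\widetilde H=\sum_i\Big[&n_i+\zeta X_i(\sigma_1+\sigma_2)+\tfrac12\zeta Jn_i\sigma_3\notag\\
&+2\zeta^2\sigma_1\sigma_2-\zeta^3J\sigma_3\Big]+\zeta^3H_{\rm rest}.
\end{align}
This is again sparse, and has weight at most $k-1$.

\begin{proposition}
\label{p:two}
Fix $\kappa\ge2$, and let $m\ge3$ and $\epsilon\le1$. Let $\zeta$ be a sufficiently small constant times $\epsilon/m^4$. If $\norm{\Delta H}_{\kappa+1}\le\zeta^4$, then $\widetilde H+\Delta H$ reduces to $\zeta^3(H+\Delta H')$ with $\norm{\Delta H'}_\kappa\le\epsilon$, error $O(Q2^{-m})$ and margin $1/2$. The isometry appends the mediators in $\ket0$ and applies a rotation of strength $O(\zeta)$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{l:sw} of Appendix~\ref{app:pert} with $H_0=\sum_in_i$, and discard $W$. This gives the stated error and rotation. Let $D_{\rm vac}$ be the interaction obtained from $D$ by taking the expectation of each term with the mediators in $\ket0$. Since $D_S$ commutes with $H_0$, it differs from this expectation only when a mediator in $S$ is occupied. Thus
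\[
H_0+D\ge(1-2\norm D_0)H_0+D_{\rm vac},
\]
which gives the margin.

First take $\Delta H=0$. Degenerate perturbation theory in $\zeta$ has no first-order term, and no cross terms between mediators through third order. At second order each mediator contributes $2\sigma_1\sigma_2-(\sigma_1+\sigma_2)^2=-2$. At third order it contributes
\[
\tfrac12J(\sigma_1+\sigma_2)^2\sigma_3-J\sigma_3=J\sigma_1\sigma_2\sigma_3 .
\]
The effective Hamiltonian is therefore a scalar plus $\zeta^3H+O(\zeta^4)$. At fixed system size, $W=O(\zeta^4)$ and $U=\id+O(\zeta)$ as $\zeta\to0$. So $D_{\rm vac}$ equals this effective Hamiltonian up to $O(\zeta^4)$ and conjugation by a unitary $\id+O(\zeta)$. Because the lower orders are scalars, the two have the same Taylor polynomial of degree three.

It remains to bound the rest uniformly in the system size. By Lemma~\ref{l:sw}, $D$ is holomorphic in the perturbation, with $\norm D_\kappa\le1$, on a ball of radius $\Omega(1/m)$. Cauchy's estimates bound the Taylor remainder by $O(m^4\zeta^4)$ in $\norm\cdot_\kappa$, and the change caused by $\Delta H$ by $O(m\zeta^4)$. Hence $\norm{\Delta H'}_\kappa=O(m^4\zeta)\le\epsilon$.
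\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Take the reflections of Proposition~\ref{p:logical}, and build $H_{\rm clk}$ with $\ell=\lceil30\log_2N\rceil$. Expand its terms in Pauli strings. Apply Proposition~\ref{p:two} until the weight is two, with $\epsilon=\lambda^2$ in the first round and $\epsilon$ equal to the previous $\zeta^4$ in each later round. The result is $\overline H(s)$. The number of rounds is constant. Each round raises $\kappa$ by one, multiplies the number of qubits by a constant, and has $\zeta=1/\poly(\ell)$. This proves (a) and fixes $\kappa$ and $\epsilon$.

Now compose the reductions of Propositions~\ref{p:two}, \ref{p:clock} and \ref{p:logical}. The total scale is $\gamma=\gamma_1\gamma_2\prod\zeta^3$. Since $\gamma_1\delta\ge2^{-\ell}$, we have $\gamma\delta\ge2^{-11\ell}/\poly(\ell)$. The gadget errors are $2^{-19\ell}\poly(\ell)$, and the error from Proposition~\ref{p:clock} is $O(2^{-2\ell}\gamma\delta)$. The total error is therefore below $\gamma\delta$. The last margin is the smallest, which proves (b).

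The composed isometry is within $\delta/2+O(2^{-3\ell})$ of $U(\ket\xi\otimes\mathcal E)\,\mathcal D_1^\dagger(\id\otimes\ket{\xi_1})$, where $U$ is a rotation of strength $O(\lambda)\le1/b$. Lemma~\ref{l:dec} of Appendix~\ref{app:dec} now gives (c), with $\mathcal D=\mathcal D_1\mathcal D_2$.
\end{proof}

\section{Discussion}
\label{sec:disc}
\noindent
Repetition averages the errors in a coefficient. The present encoding removes the dependence on the coefficient, which is why it needs no assumption on correlations. It also shows that, for control errors, a code of growing distance does not force interactions of growing weight.

The theorem is not a constant threshold. The proof needs the total error on one ring or block to be small, and these have polylogarithmic size. Independent errors of constant size, as in \cite{YBL}, are covered only if each term is the average of $K$ parallel couplers with bounded, zero-mean errors. Hoeffding's inequality then brings all terms within tolerance, with probability $1-\delta$, for $K=O(\log^{2c+1}N)$. Concatenation is the natural route to a true threshold. The obstacle is that the remainder $W$ in Lemma~\ref{l:sw} can no longer be discarded at the lowest level.

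There are three further limitations. We assume that the encoded device starts in its ground state, which is entangled, and we do not construct a preparation procedure. The system is closed and its gap is inverse polynomial, so there is no claim of protection at fixed temperature. Finally, the interaction graph is not a lattice, and the exponent $c$ is far too large for practical use. The result establishes that polynomial precision is not an intrinsic requirement of analog quantum computation.

\appendix

\section{Two perturbative lemmas}
\label{app:pert}
\noindent
The first lemma is a standard first-order estimate; compare \cite{BH}.

\begin{lemma}
\label{l:first}
Let $\Phi$ be an isometry of rank $r$ with $\norm{H\Phi}\le\alpha$. Suppose that $H$ has at most $r$ eigenvalues below $g$, where $g\ge4\alpha$. Then $H$ reduces to $\Phi^\dagger H\Phi$ with error $4\alpha^2/g$ and margin $g/2$, through an isometry within $2\alpha/g$ of $\Phi$.
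\end{lemma}

\begin{proof}
By the min-max principle, $H^2$ has $r$ eigenvalues at most $\alpha^2$. So $H$ has exactly $r$ eigenvalues in $[-\alpha,\alpha]$, and the others are at least $g$. The projector $P$ onto the former satisfies $\norm{(\id-P)\Phi}\le\alpha/g$. Hence $\Phi'=P\Phi(\Phi^\dagger P\Phi)^{-1/2}$ is an isometry onto the range of $P$ with $\norm{\Phi'-\Phi}\le2\alpha/g$. Since also $\norm{H\Phi'}\le\alpha$, replacing the block $\Phi'^\dagger H\Phi'$ by $\Phi^\dagger H\Phi$ changes $H$ by at most $4\alpha^2/g$.
\end{proof}

The second lemma handles extensive perturbations. It is the iteration of \cite{ADHH}, with the notion of support used in \cite{DV}. Let $H_0$ be the sum of a sparse family of commuting projectors, called checks. An interaction is \emph{adapted} if each $V_S$ commutes with every check whose support is not contained in $S$. Any interaction becomes adapted when each $S$ is enlarged by the supports of the checks that meet it. The new norm $\norm\cdot_\kappa$ is at most $\nu$ times the old norm $\norm\cdot_{\nu\kappa}$, for a constant $\nu$. For one-qubit checks, $\nu=1$. Writing $V(t)=e^{itH_0}Ve^{-itH_0}$, define
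\begin{align}
\mathcal PV&=\frac1{2\pi}\int_0^{2\pi}V(t)\,dt,\\
\mathcal IV&=\frac i{2\pi}\int_0^{2\pi}(t-\pi)V(t)\,dt .
\end{align}
Since $H_0$ has integer spectrum, $[H_0,\mathcal PV]=0$ and $[\mathcal IV,H_0]=\mathcal PV-V$. Both maps act termwise on adapted interactions without changing the sets $S$, and they have norms at most $1$ and $2$.

\begin{lemma}
\label{l:sw}
Let $\kappa\ge2$, and let $V$ be adapted with $v=\norm V_{\kappa+1}\le1/(160m)$. Then
\[
U^{-1}(H_0+V)U=H_0+D+W,
\]
where each $D_S$ commutes with $H_0$, and
\begin{gather*}
\norm D_\kappa\le2v,\qquad\norm{D-\mathcal PV}_\kappa\le160mv^2,\\
\norm W_\kappa\le v(80mv)^m\le2^{-m}.
\end{gather*}
The outputs $U$, $D$ and $W$ are holomorphic in $V$. If the terms of $V$ are Hermitian, so are those of $D$ and $W$, and $U$ is a rotation of strength $4v$.
\end{lemma}

\begin{proof}
Assign $[A_S,B_{S'}]$ to $S\cup S'$. This preserves adaptedness, and the commutator vanishes unless $S$ meets $S'$. From $|S|e^{-\eta|S|}\le1/(e\eta)$ we get
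\[
\norm{[A,B]}_{\beta-\eta}\le\frac4{e\eta}\norm A_\beta\norm B_\beta .
\]
Using this $r$ times with $\eta=1/(mr)$, and $(r/e)^r\le r!$, gives
\begin{equation}
\label{eq:ad}
\norm{\mathrm{ad}_A^rB}_{\beta-1/m}\le r!\,(4m\norm A_\beta)^r\norm B_\beta .
\end{equation}
Start with $D_0=0$ and $W_0=V$. Conjugating $H_0+D_j+W_j$ by $e^{A_j}$, with $A_j=\mathcal IW_j$, gives $H_0+D_{j+1}+W_{j+1}$, where $D_{j+1}=D_j+\mathcal PW_j$ and
\[
W_{j+1}=\sum_{r\ge1}\mathrm{ad}_{A_j}^r\left(\frac{D_j+W_j}{r!}+\frac{\mathcal PW_j-W_j}{(r+1)!}\right).
\]
Let $v_j=\norm{W_j}_{\kappa+1-j/m}$, and assume $v_i\le2^{-i}v$ for $i\le j$. Then $D_j$ has norm at most $2v$, and Eq.~\eqref{eq:ad} yields
\[
v_{j+1}\le5v\sum_{r\ge1}(8mv_j)^r\le80mv\,v_j\le v_j/2 .
\]
Stop at $j=m$ and sum the geometric series. Every step is a convergent power series in $V$, and $A_j$ is anti-Hermitian when $W_j$ is Hermitian.
\end{proof}

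\section{Encoding as a sum of Clifford reflections}
\label{app:logical}
\noindent
We prove Proposition~\ref{p:logical}.

\emph{The circuit.} Let $q=\lceil3\log_2N\rceil$. To each term $J\sigma$ of $H_D$ assign an interval of $\lfloor2^q|J|/L\rfloor$ addresses $k\in\{1,\dots,2^q\}$, and put $\sigma_k=\mathrm{sgn}(J)\sigma$ there. Put $\sigma_k=\id$ on unused addresses. Then $L2^{-q}\sum_k\sigma_k$ equals $H_D$ plus a scalar, up to an error $L^22^{-q}\le\delta/N$.

Prepare a control qubit and $q$ address qubits in $\ket+$, and apply $\sigma_k$ when the control is $1$ and the address is $k$. Projection of the control onto $\ket+$ then has the operator-valued expectation $\frac12(\id+2^{-q}\sum_k\sigma_k)$. Our circuit performs this test for $H_D$, undoes it, and performs the test for $H_P$.

For each term, the circuit computes a flag by $O(q)$ reversible gates, applies the sign and the controlled Pauli factors, and erases the flag. After every gate we swap its qubits into fresh ancillas in $\ket0$, so that each qubit meets at most three gates \cite{OT}. There are $\tau=O(L\log N)$ gates $v_1,\dots,v_\tau$. Each is a Pauli, controlled-Pauli, Toffoli or swap gate, so it is Hermitian and permutes basis states up to phases.

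\emph{The history states.} Add qubits $c_1,\dots,c_\tau$, with the conventions $c_0=1$ and $c_{\tau+1}=0$. These are logical qubits, distinct from the clock of Sec.~\ref{sec:protect}. Following \cite{KSV}, the \emph{history terms} are the projectors
\begin{gather*}
\proj{01}_{c_t,c_{t+1}},\\
\proj{10}_{c_{t-1},c_{t+1}}\otimes\tfrac12(\id-X_{c_t}v_t),\\
\proj0_{c_t}\otimes(\id-\proj\varphi),
\end{gather*}
the last for each ancilla with initial state $\ket\varphi$ that is first used at step $t$.

Their sum preserves the span of the strings $1^t0^{\tau-t}$, and is at least one on the complement. On that span, conjugate by the circuit $\mathcal D_1$ that undoes the gates in reverse order, each controlled by its $c_t$. The sum becomes half the Laplacian of a path, plus a nonnegative potential that vanishes for correct ancillas and is at least one at $t=0$ otherwise. The gap is thus $\Omega(\tau^{-2})$, and the kernel is the range of an isometry $\mathcal D_1^\dagger(\id\otimes\ket{\xi})$.

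The two \emph{readout terms} project onto the time at which a test is complete and onto $\ket+$ for the control. On the kernel they compress to $H_D/[2L(\tau+1)]$ and $H_P/[2L(\tau+1)]$, up to scalars and the rounding above.

\emph{The reflections.} Each history or readout term $P$ can be measured exactly by a Clifford$+T$ circuit $C$ of constant size with private ancillas in $\ket0$. Indeed, one applies a Hadamard test to each tensor factor and combines the outcomes with Toffoli gates. Thus $P=\bra0C^\dagger\,\proj0_{\rm out}\,C\ket0$. Pad the circuits so that all have the same number $t_0$ of $T$ gates.

Replace each $T$ by a CNOT onto a private qubit in $\ket T=(\ket0+e^{i\pi/4}\ket1)/\sqrt2$. Projecting that qubit onto $\ket0$ applies $T/\sqrt2$ \cite{BK}. Call the resulting Clifford circuit $C'$. Let $\mathsf S$ swap these $t_0$ qubits and the output qubit with $t_0+1$ further private qubits in $\ket0$. The expectation of $\mathsf S$ in the state of the latter is the projector onto $\ket{0\cdots0}$. Hence $R=-C'^\dagger\mathsf SC'$ is a Clifford reflection, and the expectation of $\Pi=(\id-R)/2$ in the state of all private qubits is
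\begin{equation}
\label{eq:compress}
\tfrac12(\id+2^{-t_0}P).
\end{equation}
The private qubits are held in $\ket0$ or $\ket T$ by \emph{pins}, namely the Clifford reflections $Z$ or $(X+Y)/\sqrt2$. The resulting family is sparse and has $M=O(L\log N)$ members.

\emph{The weights.} Let $\omega_1=N^{-16}$, $\omega_2=N^{-8}$ and $\omega_3=N^{-2}$. Give weight $1$ to the pins and $\omega_1$ to the history terms. Give the readout terms weights $\omega_1\omega_2(1-s+\omega_3)$ and $\omega_1\omega_2(s+\omega_3)$. Denote the actual readout weights by $\omega_1\omega_2\alpha_D$ and $\omega_1\omega_2\alpha_P$.

Apply Lemma~\ref{l:first} to the pinned subspace, use Eq.~\eqref{eq:compress}, drop the scalar, and apply the lemma again to the history states. All terms are positive semidefinite, so the eigenvalue hypotheses hold with $g=1/2$ and $g=\Omega(\omega_1\tau^{-2})$. The errors are $O(M^2\omega_1^2)$ and $O(\tau^2\omega_1\omega_2^2)$. Up to rounding, the result is $\gamma_1H(s')$ with
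\[
\gamma_1=\frac{\omega_1\omega_2(\alpha_D+\alpha_P)}{2^{t_0+2}L(\tau+1)},\qquad s'=\frac{\alpha_P}{\alpha_D+\alpha_P}.
\]
Since $M,\tau=O(N^2)$, both errors and the rounding are $O(\gamma_1\delta/N)$. The margin exceeds $3L\gamma_1$ by a growing factor, and the isometry deviates from the ideal one by $O(M\omega_1+\tau^2\omega_2)\le\delta/2$. At $s\in\{0,1\}$ we have $|s'-s|\le4\omega_3$, so replacing $s'$ by $s$ adds an error of at most $8\gamma_1\delta/N$. \qed

\section{Derivation of Eq.~\eqref{eq:main}}
\label{app:clock}

\subsection{Reduction to legal strings}

\begin{lemma}
\label{l:kl}
Let $O$ act on fewer than $m$ qubits. Then $\iota_{z'}^\dagger O\iota_z$ is a multiple of $R_a$ if one string is in the interior of the bottom side of ring $a$ and the other is on its right side. Otherwise it is a multiple of $\id$.
\end{lemma}

\begin{proof}
The element vanishes unless $z$ and $z'$ differ in fewer than $m$ bits. In particular, the bottom side of a ring is not connected to its top side. Outside the exceptional case, each gate remaining in $u_{z'}^\dagger u_z$ therefore corresponds to a differing bit. In the exceptional case the same holds after using Eq.~\eqref{eq:transv} to write $u_z\mathcal E=u_{a,j+1}^\dagger\cdots u_{a,b}^\dagger\mathcal ER_a$ for the bottom string $z=(j,0)$. Conjugation by transversal gates does not change the positions $j$ on which an operator acts. What remains between $\mathcal E^\dagger$ and $\mathcal E$ thus acts on fewer than $2m$ qubits of each block, and gives a scalar by the code distance.
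\end{proof}

The next lemma shows that an extensive interaction has only a small effect once it commutes with $\Hp$.

\begin{lemma}
\label{l:ext}
Let $B$ be an interaction whose terms are Hermitian, commute with $\Hp$ and have $|S|<m$. For some real $E_B$,
\[
\pm(B-E_B)\le O(b^2)\norm B_0\,(\Hp+1).
\]
\end{lemma}

\begin{proof}
Terms containing a child of the root have total norm at most $2\norm B_0$. Any other term maps the range of $\iota_o$ into the kernel of $\Hp$ while leaving those children empty. It therefore leaves the clock at $o$, and Lemma~\ref{l:kl} gives $B_S\iota_o=e_S\iota_o$ for a scalar $e_S$.

The range of $\iota_o$ is a tensor product over clock qubits and blocks. So $B_S-e_S$ annihilates every state in which the clock qubits of $S$ are empty and the blocks meeting $S$ are in the code space. Let $\hat n$ count occupied clock qubits and blocks outside the code space. Summing over $S$, with $E_B=\sum e_S$, gives
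\[
\pm(B-E_B)\le2\norm B_0\,(b\,\hat n+1).
\]

It remains to show $\hat n\le O(b)(\Hp+1)$. Both sides preserve the clock string, so fix one that violates $j$ clock checks. Its occupied qubits form a forest. Every component not attached to the root violates a check, as does every branching in the binary tree. The forks at the ends of the stalks at most double the number of leaves. There are thus at most $2(j+2)$ leaves and $O(b(j+1))$ occupied qubits. For all but $O(b(j+1))$ blocks, every window is empty. The code checks of such a block are the ordinary ones, and their sum dominates its contribution to $\hat n$.
\end{proof}

Let $V_{\rm hop}=H_{\rm clk}-\Hp$ and $\kappa_0=3\nu$. Apply Lemma~\ref{l:sw} with $H_0=\Hp$ and $\kappa=2$ to the adapted form of $V_{\rm hop}+\Delta H$, for which $v=O(\lambda)$. Discard $W$ and all terms of $D$ with $|S|\ge m$. There are $2^\ell\poly(\ell)$ qubits, so this costs $2^{-19\ell}\poly(\ell)$ in operator norm.

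What remains of $D$ is $\mathcal PV_{\rm hop}+B$, with $\norm B_2=O(m\lambda^2)$. Since $b^2\lambda\ll1$, Lemma~\ref{l:ext} applied to this sum separates the kernel of $\Hp$ from its complement with margin $1/2$.

On the kernel, $\mathcal PV_{\rm hop}$ has the same matrix elements as $V_{\rm hop}$. In the basis of the $\iota_z$, the Hamiltonian there is $E_B+\lambda\mathcal H$, where
\begin{align}
\mathcal H&=\mathcal L+\mu\sum_a\Lambda_a+\Xi,\\
\mathcal L&=\sum_{z\ne o}\big(\ket z-r_z\ket{z^-}\big)\big(\bra z-r_z\bra{z^-}\big),\\
\Lambda_a&=\proj{z_a}+\proj{z_a'}-\big(\ket{z_a}\bra{z_a'}+{\rm h.c.}\big)R_a .
\end{align}
Here $z^-$ is the parent of $z$ in $\mathcal T$, $r_z$ is the bias of the edge between them, and $z_a,z_a'$ are the ends of link $a$. The matrix $\Xi$ represents $(B-E_B)/\lambda$.

Let $\rho(z,z')$ be the product of the biases along the path from $z$ to $z'$ in $\mathcal T$. We claim that
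\begin{equation}
\label{eq:Xi}
\norm{\Xi(z,z')}\le\eta\,\rho(z,z'),\qquad\eta=O(b^2m\lambda)=O(b^{-11}).
\end{equation}
On the diagonal this is Lemma~\ref{l:ext}. If the strings differ in $k\ge1$ bits, only terms containing all of those bits contribute, for a total of at most $e^{-2k}\norm B_2/\lambda$. Each edge of the path outside the rings is a differing bit, so $\rho\ge4^{-k}\ge e^{-2k}$.

By Lemma~\ref{l:kl} and $R_a=\id-2\Pi_a$,
\begin{equation}
\mathcal H=\mathcal H_1\otimes\id+Y,\qquad Y=\sum_aY_a\otimes\Pi_a,
\end{equation}
with scalar Hermitian matrices $\mathcal H_1$ and $Y_a$. The matrix $Y_a$ is supported on ring $a$, and equals $2\mu(\ket{z_a}\bra{z_a'}+{\rm h.c.})$ up to $O(\eta)$ in each entry. The rings are disjoint, so $\norm Y=O(\mu)$.

\subsection{The clock wave function}
Each ring has a very small amplitude, so we need pointwise control of the ground state of $\mathcal H_1$. Put $\theta(z)=\rho(o,z)$. Then $\mathcal L\theta=0$, and on ring $a$
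\begin{equation}
\theta^2=p\,w_a,\qquad p=4^{-\ell_0-4\ell}.
\end{equation}
Note that $p\ge2^{-10\ell}$ and $Mp\le2^{-8\ell}$.

Contracting each ring turns $\mathcal T$ into a tree of degree at most three with biases at most $1/2$. Hence, for every $z$,
\begin{equation}
\label{eq:sum}
\sum_x\rho(z,x)^2\le4b\Big(1+\sum_{j\ge1}3\cdot2^{j-1}4^{-j}\Big)=10b .
\end{equation}
If $x_0$ is the vertex nearest to $x$ on the path from $z$ to $z'$, then $\rho(z,x)\rho(x,z')=\rho(z,z')\rho(x_0,x)^2$. Paths have length $O(b)$, so
\[
\sum_x\rho(z,x)\rho(x,z')\le\Gamma\rho(z,z'),\qquad\Gamma=\Theta(b^2).
\]
The norm $\norm A_\rho=\Gamma\max_{z,z'}|A(z,z')|/\rho(z,z')$ is therefore submultiplicative. It satisfies
\begin{equation}
\label{eq:schur}
\sum_{z'}|A(z,z')|\,\theta(z')\le\norm A_\rho\,\theta(z),
\end{equation}
and by the Schur test it dominates the operator norm.

Let $G$ be the inverse of $\mathcal L$ with the row and column of $o$ deleted, extended by zero. On functions vanishing at $o$, the map $f(z)\mapsto f(z)-r_zf(z^-)$ is inverted by summing over the ancestors $x\ne o$ of $z$, including $z$, with weights $\theta(z)/\theta(x)$. Thus
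\[
G(z,z')=\theta(z)\theta(z')\sum_x\theta(x)^{-2},
\]
where $x\ne o$ runs over the common ancestors. Each of the $O(b)$ summands is at most $\rho(z,z')$, so $\norm G_\rho=O(b^3)$.

Let $E_*$ be the lowest eigenvalue of $\mathcal H_1$, and put $\Sigma=\mathcal H_1-\mathcal L-E_*$. By Eq.~\eqref{eq:Xi}, $|E_*|\le\norm{\mathcal H_1-\mathcal L}_\rho=O(b^2\mu)$. Hence $\norm\Sigma_\rho=O(b^4\mu)=O(b^{-4})$. The series
\[
G_1=\sum_{k\ge0}(-G\Sigma)^kG
\]
converges, has $\norm{G_1}_\rho=O(b^3)$, and inverts $\mathcal H_1-E_*$ with $o$ deleted. Also, on states that vanish at $o$,
\begin{equation}
\label{eq:dir}
\mathcal H-E_*\ge\norm G^{-1}-\norm\Sigma-\norm Y=\Omega(b^{-3}),
\end{equation}
and likewise for $\mathcal H_1$.

The ground state $\phi$ of $\mathcal H_1$ can therefore be normalized by $\phi(o)=1$. Its eigenvalue equation reads $\phi=\theta-G_1\Sigma\theta$, so Eq.~\eqref{eq:schur} gives
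\begin{equation}
\label{eq:phi}
\phi(z)=\theta(z)[1+O(1/b)]\quad\text{for every }z .
\end{equation}
In particular $1\le\norm\phi^2=O(b)$ by Eq.~\eqref{eq:sum}, and the part of $\phi$ on all rings has squared norm $O(bMp)$.

\subsection{The logical Hamiltonian}
Regard $\phi$ as the map $\phi\otimes\id$, and let $\Psi=(\id+G_1Y)^{-1}\phi$. Then $\bra o\Psi=\id$. Since $\Psi=\phi-G_1Y\Psi$, the map $(\mathcal H-E_*)\Psi$ vanishes away from $o$, and so equals $\ket o\otimes F$ for a logical operator $F$. Multiplying on the left by $\Psi^\dagger$ and by $\phi^\dagger$ gives
\begin{equation}
\label{eq:F}
F=\Psi^\dagger(\mathcal H-E_*)\Psi=\sum_{k\ge0}\phi^\dagger Y(-G_1Y)^k\phi .
\end{equation}
The series converges because $\norm{G_1}\norm Y=O(b^{-5})$.

Only entries of $G_1$ between ring strings enter Eq.~\eqref{eq:F}. A path between different rings crosses two stalks, so it has $\rho\le2^{-8\ell}$. Deleting all such entries changes this $4bM\times4bM$ matrix by $O(b^4M2^{-8\ell})$ in norm. It therefore changes $F$ by
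\[
O(bMp\cdot\mu^2\cdot b^4M2^{-8\ell})=O(\mu p\,2^{-6\ell}).
\]
After the deletion each product involves a single ring, and $\Pi_a^2=\Pi_a$. The series becomes exactly $\sum_ac_a\Pi_a$ with real $c_a$. By Eq.~\eqref{eq:phi}, the term $k=0$ contributes
\[
pw_a\left[4\mu(1+O(1/b))+O(b^2\eta)\right]
\]
to $c_a$, and the other terms contribute $O(b^4\mu^2pw_a)$. Thus
\begin{equation}
F=4\mu p\Big[\sum_aw_a'\Pi_a+O(2^{-6\ell})\Big],
\end{equation}
with $w_a'=w_a[1+O(1/b)]$. In particular $\norm F=O(\mu pM)$.

Finally,
\[
\norm{\Psi-\phi}=O(b^{-5}\sqrt{bMp})=O(2^{-4\ell}).
\]
The isometry $\Phi_1=\Psi(\Psi^\dagger\Psi)^{-1/2}$ therefore compresses $\mathcal H-E_*$ to $[F+O(2^{-4\ell}\norm F)]/\norm\phi^2$. Since $\Psi^\dagger\Psi\ge\id$, it satisfies $\norm{(\mathcal H-E_*)\Phi_1}\le\norm F$. Equation~\eqref{eq:dir} holds on a subspace whose codimension is the rank of $\Phi_1$. Hence Lemma~\ref{l:first} applies with $g=\Omega(b^{-3})$, and adds an error $O(b^3\norm F^2)$.

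Restore the factor $\lambda$ and set $\gamma_2=4\lambda\mu p/\norm\phi^2$. All errors, including the terms discarded at the start, are $O(2^{-3\ell}\gamma_2)$. The margin is $\Omega(\lambda b^{-3})\ge\gamma_2$. Removing the ring components of $\phi$ changes the isometry by $O(\sqrt b\,2^{-4\ell})$, and $u_z=\id$ on all other strings. The isometry thus has the form stated in Proposition~\ref{p:clock}. \qed

\section{Decoding the rotated code}
\label{app:dec}
\noindent
The rotation $U$ is unknown, and in general it is far from the identity. Let $\mathcal D_2$ unencode each block into a logical qubit and syndrome qubits. Conditioned on the syndrome, it then applies the logical correction for the minimum-weight error, treating $X$ and $Z$ errors separately. That error can be found by dynamic programming across the planar patch in time $2^{O(m)}=\poly(N)$. For a logical qubit, $\mathcal D_2^\dagger Z\mathcal D_2$ is $\overline Z$ times a function of the $Z_f$, so it can be evaluated from a computational basis measurement. As $\mathcal D_1$ permutes basis states, this gives the classical readout in Theorem~\ref{thm}(c).

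\begin{lemma}
\label{l:dec}
Let $\Phi=U(\ket\xi\otimes\mathcal E)$, where $U$ is a rotation of strength at most $1/b$. Then $\norm{\mathcal D_2\Phi-\id\otimes\ket{\xi'}}=O(2^\ell e^{-2m})$ for some state $\ket{\xi'}$.
\end{lemma}

\begin{proof}
Fix a block. Expand each $e^{A_j}$ in a Dyson series in the terms $A_{j,S}$ that meet the block. The other terms generate unitaries that do not act on it. Weight the norm of each product by $e^{2\sum|S|}$, where the sum runs over its inserted terms. The weighted total is at most $\exp(b\sum_j\norm{A_j}_2)\le e$. So $U$ is within $e^{1-2m}$ of a sum of operators that each act on at most $m$ qubits of the block, and arbitrarily elsewhere.

Such errors are corrected exactly. For a Pauli operator $\sigma$ on the logical qubit of the block, it follows that
\[
\norm{\sigma\mathcal D_2\Phi\sigma-\mathcal D_2\Phi}\le2e^{1-2m}.
\]
For a logical Pauli string the bound grows by at most the number of blocks, which is at most $2^\ell$. The average of $\sigma\mathcal D_2\Phi\sigma$ over all strings has the form $\id\otimes\ket{\xi'}$. Normalizing $\ket{\xi'}$ at most doubles the error.
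\end{proof}

\end{document}
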